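\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cstar}{C$^*$-algebra}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\newenvironment{pf}{{\it Proof.}}{\hfill$\square$\vspace{3mm}}
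\newenvironment{pfof}[1]{{\it Proof of #1.}}{\hfill$\square$\vspace{3mm}}

\title{Approximately inner flows on Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the converse of the Powers--Sakai ground state theorem for unital
Kirchberg algebras: a flow is approximately inner if and only if it has a
ground state and a ceiling state. An action of $\R^k$ is approximately inner
if and only if all its one-parameter subgroups are. More generally, ground
states determine when an action is a limit of cocycle perturbations of a given
$\Oi$-absorbing action. Up to mutual approximation the $\Oi$-absorbing actions
are classified by the closed subsets of the sphere $S^{k-1}$.
\medskip

MSC(2020) 46L55, 46L35
\end{abstract}

\section{Introduction}

A flow $\alpha$ on a \cstar\ $A$ is approximately inner if there are
self-adjoint $h_n\in A$ such that $\Ad e^{ith_n}(a)\to\alpha_t(a)$ for each
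$a\in A$, uniformly for bounded $t$. This is the way time evolutions are built
in quantum statistical mechanics \cite{BR}. Powers and Sakai \cite{PS} proved
that such a flow on a unital algebra has a ground state, and hence also a
ceiling state, that is, a ground state for $t\mapsto\alpha_{-t}$. If $A$ has a
tracial state the flow also has KMS states at all inverse temperatures. Their
conjecture that every flow on a UHF algebra is approximately inner was refuted
by Matui and Sato \cite{MS14}, following work of Kishimoto \cite{K03}.

One therefore wants to recognize the approximately inner flows among all
flows, particularly on simple algebras. Kishimoto and Robinson \cite{KR}
introduced quasi-diagonal flows with this problem in view; see also
\cite{K12,K14}. Criteria are known for special families of flows, for instance
on crossed products of commutative algebras \cite{CT}. Here we solve the
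problem for arbitrary flows on unital Kirchberg algebras, that is, on unital
separable nuclear simple purely infinite \cstar s.

Throughout $G=\R^k$, and an {\em action} is a strongly continuous action of
$G$. We call it {\em approximately inner} if it is a limit, in the above
sense, of actions $t\mapsto\Ad\exp(i\sum_jt_jh_j)$ given by {\em mutually
commuting} self-adjoint elements $h_1,\ldots,h_k$ of the algebra.

\begin{theo}\label{AI}
Let $\alpha$ be an action of $\R^k$ on a unital Kirchberg algebra. The
following are equivalent.
\begin{enumerate}
\item $\alpha$ is approximately inner.
\item For each unit vector $\xi\in\R^k$ the flow $s\mapsto\alpha_{s\xi}$ is
approximately inner.
\item For each unit vector $\xi\in\R^k$ the flow $s\mapsto\alpha_{s\xi}$ has a
ground state.
\end{enumerate}
In particular, a flow on a unital Kirchberg algebra is approximately inner if
and only if it has a ground state and a ceiling state.
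\end{theo}

The algebra need not satisfy the universal coefficient theorem, and no
outerness or absorption property is asked of $\alpha$. The theorem is the
extreme case of a comparison theorem for two actions. An {\em cocycle} for an
action $\beta$ on a unital algebra is a norm-continuous family of unitaries
with $u_{s+t}=u_s\beta_s(u_t)$. We call $\beta$ {\em $\Oi$-absorbing} if it is
cocycle conjugate to $\beta\otimes\id_{\Oi}$.

\begin{definition}
For an action $\alpha$ on a unital \cstar, $\Sigma(\alpha)$ denotes the set of
$\xi\in S^{k-1}$ such that $s\mapsto\alpha_{s\xi}$ has a ground state.
\end{definition}

\begin{theo}\label{main}
Let $B$ be a unital Kirchberg algebra with an $\Oi$-absorbing action $\beta$.
Let $A$ be an infinite-dimensional simple nuclear C$^*$-subalgebra of $B$
containing the unit, and let $\alpha$ be any action on $A$. The following are
equivalent.
\begin{enumerate}
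\item There are $\beta$-cocycles $u^n$ such that
$\Ad u^n_t\beta_t(a)\to\alpha_t(a)$ for each $a\in A$, uniformly for bounded
$t$.
\item $\Sigma(\beta)\subset\Sigma(\alpha)$.
\end{enumerate}
\end{theo}

Here $A$ need not be $\beta$-invariant. Some hypothesis on $\beta$ is needed.
The gauge flow on the Cuntz algebra $\mathcal{O}_n$ has $\Sigma=\emptyset$,
but every limit of its cocycle perturbations has a KMS state, while the
trivial flow on $\mathcal{O}_n$ has none.

Let us call two actions on $B$ {\em approximately equivalent} if each is a
limit of cocycle perturbations of the other.

\begin{cor}\label{class}
Let $B$ be a unital Kirchberg algebra. Then $\Sigma$ induces a bijection from
the approximate equivalence classes of $\Oi$-absorbing actions of $\R^k$ on
$B$ onto the closed subsets of $S^{k-1}$. For flows there are exactly four
classes.
\end{cor}

Taking $k=2$ and $\Sigma=\{(\pm1,0),(0,\pm1)\}$ we obtain two commuting
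approximately inner flows whose product is not approximately inner. So in
Theorem~\ref{AI} it is not enough to test the coordinate directions.

The closest earlier results on Kirchberg algebras are Szab\'o's classification
of Rokhlin flows \cite{Sz} and the existence and uniqueness theorems of Gabe
and Szab\'o \cite{GS}. For $\R^k$ these concern target actions with the
Rokhlin property, for which $\Sigma(\beta)$ is empty. Theorem~\ref{AI}
concerns the trivial target action, for which $\Sigma(\beta)$ is the whole
sphere. The difficulty is then to keep the energy bounded. We cut it off by an
almost central positive element, and use ground states to move the boundary of
the cut-off into its interior. This produces an almost central, almost
invariant projection, whose class is then corrected by equivariant
$KK$-theory.

Several ingredients are borrowed. The form of the intertwiner in
Lemma~\ref{int} comes from Matui and Sato \cite{MS12}. The passage from a
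cut-off to a projection uses the scaling elements of Blackadar and Cuntz
\cite{BC}, as in \cite{PR}. The set $\Sigma$, and the estimate (\ref{ball})
below, are analogous to the invariant and the geometric argument of Bieri and
Strebel for metabelian groups \cite{BiS}. The index in Lemma~\ref{index} is a
variant of Paschke duality; compare \cite{Th}.

Pure infiniteness is essential to our method, and we give no criterion for
stably finite algebras. Examples~\ref{ex1} and \ref{ex2} show that ground and
ceiling states do not suffice there. They also give negative answers to two
questions in \cite{KR}: whether approximate innerness passes to invariant
subalgebras, and whether a quasi-diagonal flow on an AF algebra must be
approximately inner. The AF algebra in the second example is not simple.

Section~2 contains the basic properties of $\Sigma$, its range, and the
examples. In Section~3 we construct the cut-off. In Section~4 we deduce
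Theorems~\ref{main} and \ref{AI} and Corollary~\ref{class}.

\section{Ground states}

We write $\Sp(x)$ for the Arveson spectrum of $x$, with the convention that
$\gamma_t(x)=e^{it\cdot p}x$ gives $\Sp(x)\subset\{p\}$. If $x$ and $y$ have
compact spectra then $\Sp(xy)\subset\Sp(x)+\Sp(y)$.

\begin{lem}\label{ground}
Let $\gamma$ be an action on a unital \cstar\ and let $\xi\in S^{k-1}$. The
following are equivalent.
\begin{enumerate}
\item $\xi\in\Sigma(\gamma)$.
\item $\gamma$ has a non-zero covariant representation whose unitary group has
spectrum in $\{p:\ p\cdot\xi\geq0\}$.
\item $s\mapsto\gamma_{s\xi}$ has a non-zero covariant representation whose
generator is bounded below.
\item There is no finite family $(x_j)$ with compact spectra in
$\{p:\ p\cdot\xi<0\}$ such that $\sum_jx_j^*x_j$ is invertible.
\end{enumerate}
The set $\Sigma(\gamma)$ is closed and is unchanged by cocycle perturbations.
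\end{lem}
\begin{pf}
The ground states of $s\mapsto\gamma_{s\xi}$ form a compact convex
$\gamma$-invariant set. If it is non-empty it has a fixed point, whose GNS
representation gives (2). Clearly (2) implies (3). In a representation as in
(3), any family as in (4) annihilates the vectors with spectral support near
the bottom of the spectrum. So (3) implies (4).

Assume (4). The elements with compact spectrum in $\{p\cdot\xi<0\}$ then
generate a proper left ideal, and some state $\omega$ vanishes on it. By
smoothing, $\omega(x^*x)=0$ whenever the spectrum of $x$ for
$s\mapsto\gamma_{s\xi}$ is a compact subset of $(-\infty,0)$. Thus $\omega$ is
a ground state by 5.3.19 of \cite{BR}.

The failure of (4) is an open condition on $\xi$. Finally, a cocycle for a
flow is cohomologous to a differentiable one (Lemma~1.1 of \cite{K00}). So it
changes the generator in (3) only by a bounded perturbation and a unitary
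conjugation.
\end{pf}

\begin{prop}\label{nec}
In Theorem~\ref{main}, $(1)$ implies $(2)$.
\end{prop}
\begin{pf}
Put $\gamma^n_t=\Ad u^n_t\beta_t$ and let $\xi\notin\Sigma(\alpha)$. Take
$x_j\in A$ violating Lemma~\ref{ground}(4). Take $f\in L^1(G)$ such that
$p\mapsto\int f(t)e^{it\cdot p}dt$ has compact support in $\{p\cdot\xi<0\}$
and equals $1$ near each $\Sp(x_j)$. Then
$\int f(t)\gamma^n_t(x_j)dt\to x_j$. For large $n$ these elements show that
$\xi\notin\Sigma(\gamma^n)=\Sigma(\beta)$.
\end{pf}

In a direction with no ground state the energy can be lowered almost
isometrically.

\begin{lem}\label{lower}
Let $\gamma$ be an action on a unital \cstar\ which fixes a sequence of
isometries $r_1,r_2,\ldots$ with orthogonal ranges, and let
$\xi\notin\Sigma(\gamma)$. There is a compact set
$M\subset\{p:\ p\cdot\xi\geq4\}$ such that for all $N\in\N$ and $\eps>0$ there
is a contraction $s$ with $\|s^*s-1\|<\eps$ and $\Sp(s)\subset-NM$.
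\end{lem}
\begin{pf}
Take $x_j$ violating Lemma~\ref{ground}(4), with $h=\sum x_j^*x_j\geq1$. Let
$M_1$ be a compact convex subset of $\{p\cdot\xi>0\}$ whose interior contains
each $-\Sp(x_j)$. Let $f$ be a real polynomial close to $\lambda^{-1/2}$ on
$[1,\|h\|]$. Put $\bar h=\int g(t)\gamma_t(h)dt$, where $g$ is a probability
density whose Fourier transform has very small support. Then
$1\leq\bar h\leq\|h\|$, and $\Sp(f(\bar h))$ is so close to $\{0\}$ that all
the elements $\gamma_t(x_j)f(\bar h)$ have spectrum in $-M_1$.

Now $f(\bar h)\bar hf(\bar h)$ is close to $1$. Approximating the middle
factor by a convex combination of translates of $h$, we obtain finitely many
$y_m$ with spectra in $-M_1$ and $\sum y_m^*y_m$ close to $1$. So a multiple
$s_1$ of $\sum r_my_m$ is a contraction with spectrum in $-M_1$, and
$\|s_1^*s_1-1\|$ can be made arbitrarily small. Fix $l\in\N$ such that
$M=lM_1$ lies in $\{p\cdot\xi\geq4\}$, and take $s=s_1^{lN}$.
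\end{pf}

\begin{prop}\label{range}
Every closed subset of $S^{k-1}$ equals $\Sigma(\gamma)$ for some action
$\gamma$ on $\Oi$.
\end{prop}
\begin{pf}
The trivial action gives the sphere. Any other closed set is a countable
intersection of sets
$$
S_M=\{\xi\in S^{k-1}:\ \max_{\mu\in M}\mu\cdot\xi\geq0\},
$$
with $M\subset\R^k$ finite and non-empty. Restrictions and products of ground
states are ground states, so $\Sigma$ takes tensor products to intersections.
As countable tensor powers of $\Oi$ are isomorphic to $\Oi$, it suffices to
realize $S_M$.

Let $C=\bigotimes_{n\in\Z}\Oi$. Write $c^{(n)}$ for $c$ placed in the $n$th
factor, and let $\theta$ be the shift $c^{(n)}\mapsto c^{(n-1)}$. Let $D$ be
the universal \cstar\ generated by a unital copy of $C$ and isometries
$v_1,v_2,\ldots$ with orthogonal ranges such that $v_jc=\theta(c)v_j$. This is
the Toeplitz algebra of the correspondence $\ell^2\otimes C$ with left action
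$\theta^{-1}$. So $D$ is nuclear (4.6.25 of \cite{BO}), and $C\to D$ is a
$KK$-equivalence \cite{Pim}. No non-zero element of $C$ acts compactly on the
correspondence, so $D$ is also its Cuntz--Pimsner algebra. Since $C$ is simple
and no positive tensor power of the correspondence is trivial, $D$ is simple
\cite{Sch}. Hence $D\otimes\Oi\cong\Oi$ by the Kirchberg--Phillips theorem
\cite{Ror}, and it is enough to construct the action on $D$.

Choose non-zero projections $q_\mu\in\Oi$, $\mu\in M$, with sum $1$, and put
$u_t=\sum_\mu e^{-it\cdot\mu}q_\mu$. Let $\gamma_t$ act as $\Ad u_t$ on the
factors of $C$ with $n\geq0$ and trivially on the others, and put
$\gamma_t(v_j)=v_ju_{-t}^{(0)}$. This respects the relations and defines an
action. The elements $x_\mu=v_1q_\mu^{(0)}$ satisfy $\Sp(x_\mu)=\{\mu\}$ and
$\sum x_\mu^*x_\mu=1$. So $\Sigma(\gamma)\subset S_M$.

Conversely, suppose that $m=\max_\mu\mu\cdot\xi\geq0$. Put
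$h=\sum_\mu(m-\mu\cdot\xi)q_\mu\geq0$ and choose a state $\varphi$ of $\Oi$
with $\varphi(h)=0$. On the GNS space of $\bigotimes_n\varphi$ we have the
positive operator $H=\sum_{n\geq0}h^{(n)}$ and the canonical unitary $\Theta$
implementing $\theta$, with $\Theta^*H\Theta=H-h^{(0)}$. Let $\ell_j$ be the
creation operators and $H'$ the number operator on the full Fock space over
$\ell^2$. In the representation $c\mapsto c\otimes1$,
$v_j\mapsto\Theta\otimes\ell_j$ of $D$, the flow $s\mapsto\gamma_{s\xi}$ is
generated by $H\otimes1+m\otimes H'\geq0$. Thus $\xi\in\Sigma(\gamma)$.
\end{pf}

The following two examples are not used in the proofs of the theorems.

\begin{example}\label{ex1}
There is a flow $\gamma$ on the CAR algebra $D$ which is not approximately
inner, although $\gamma\otimes\id$ is approximately inner on $D\otimes\Oi$.
\end{example}

By Corollary~3.2 of \cite{ET} there is a $2\pi$-periodic flow $\gamma$ on $D$
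which has KMS states exactly at the integer inverse temperatures. It is not
approximately inner, by \cite{PS}. Limit points of its KMS states at
$\pm\infty$ are ground and ceiling states, so Theorem~\ref{AI} applies to
$\gamma\otimes\id$. Thus approximate innerness does not pass to invariant
subalgebras. By the same theorem it does pass from a unital algebra to an
invariant Kirchberg subalgebra containing the unit.

\begin{example}\label{ex2}
There is a quasi-diagonal flow on a unital AF algebra which is not
approximately inner.
\end{example}

Let $S$ be the unilateral shift, let $\mathcal{T}=C^*(S^*\oplus S)$, and let
$\tau_t$ multiply the generator by $e^{it}$. Then $\mathcal{T}$ is an
extension of $C(\T)$ by $\K\oplus\K$. Kishimoto observed in Section~2 of
\cite{K14} that the truncated shifts give an equivariant embedding of
$\mathcal{T}$ in $\prod M_n/\bigoplus M_n$, for $2\pi$-periodic flows on the
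$M_n$. We lift it by the Choi--Effros theorem, average over a period, and
tensor with the expectations of $D$ onto its matrix subalgebras. By
Theorem~1.5 of \cite{KR} the resulting maps show that $\tau\otimes\id$ is
quasi-diagonal on $\mathcal{T}\otimes D$.

With $\gamma$ as in Example~\ref{ex1}, let $D'\subset\mathcal{T}\otimes D$ be
the inverse image of the set of functions $e^{is}\mapsto\gamma_s(a)$,
$a\in D$. It is invariant, so the restricted flow is quasi-diagonal by
Corollary~1.2 of \cite{KR}. It is an extension of $D$ by
$(\K\oplus\K)\otimes D$, so it is AF \cite{Br}. The induced flow on the
quotient is $\gamma$. Hence the flow on $D'$ is not approximately inner.

\section{An absorption theorem}

From now on $A,B,\alpha,\beta$ are as in Theorem~\ref{main} and
$\Sigma(\beta)\subset\Sigma(\alpha)$. Neither condition of that theorem is
changed by a cocycle perturbation of $\beta$. Since $\Oi\cong\Oi\otimes\Oi$,
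we may therefore assume that
$$
B=\Oi\otimes B_1,\qquad\beta=\id\otimes\beta',
$$
where $\beta'$ fixes isometries $r_1,r_2,\ldots\in B_1$ with orthogonal
ranges. Note that $\Sigma(\beta')=\Sigma(\beta)$. We fix a non-zero projection
$q\in\Oi$ with $q\oplus q\sim q$.

All Hilbert modules are countably generated, and $\K$ and $\calL$ denote the
compact and the adjointable operators. An {\em $A$-module} is a Hilbert module
with a unital representation of $A$, always written $\pi$. For an operator $V$
between $A$-modules we put $[a,V]=\pi(a)V-V\pi(a)$. We call $V$ {\em
$(\F,\eps)$-central} if $\|[a,V]\|\leq\eps$ for $a\in\F$.

A {\em $G$-module} is a Hilbert $B$-module with a strongly continuous linear
action $U$ of $G$ such that $U_t(xb)=U_t(x)\beta_t(b)$ and
$\langle U_tx,U_ty\rangle=\beta_t(\langle x,y\rangle)$. For an operator $V$
between $G$-modules we put $t\cdot V=U_tVU_{-t}$. This action is strongly
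continuous on the compact operators, and $\Sp(V)$ refers to it. We call $V$
{\em $\eps$-invariant} if $\|t\cdot V-V\|\leq\eps$ for $|t|\leq1$. For
$\lambda\in\R^k$ we write $E[\lambda]$ for $E$ with the action
$e^{it\cdot\lambda}U_t$.

A {\em system} is a Hilbert $B$-module with both structures. It is {\em
covariant} if $t\cdot\pi(a)=\pi(\alpha_t(a))$. The aim of this section is the
following result.

\begin{theo}\label{abs}
Let $\F\subset A$ be finite and $\eps>0$. Let $E_0$ be a covariant system and
$T\in\K(E_0)$ a contraction. Then there are a system $E$, positive
contractions $e,e'\in\K(E)$, and contractions $X\in\K(E_0,E)$ and $Y\in\K(E)$
with the following properties.
\begin{enumerate}
\item $\|t\cdot\pi(a)-\pi(\alpha_t(a))\|\leq\eps$ on $E$, for $a\in\F$ and
$|t|\leq1$.
\item $e,e',X,Y$ are $(\F,\eps)$-central and $\eps$-invariant.
\item $ee'=e'$, $e'X=X$, $e'Y=Y$, and
$$
\|X^*XT-T\|\leq\eps,\qquad\|e-e'-Y^*Y\|\leq\eps.
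$$
\item $\calL(E)$ contains a sequence of invariant isometries with orthogonal
ranges which commute with $\pi(A)$, $e$ and $e'$.
\item There are a finite direct sum $E'$ of $G$-modules $qB[\nu]$, and
$\eps$-invariant contractions $Z_1\in\K(E',E)$ and $Z_2\in\K(E,E')$, such that
$Z_1^*eZ_1=1$ and $\|Z_2^*Z_2-e'\|\leq\eps$.
\end{enumerate}
\end{theo}

The main point is (3): the operator $Y$ moves the boundary $e-e'$ into the
region where $e'=1$.

We need two lemmas, and we use the following standard fact \cite{Ror}. The
compact operators on a non-zero Hilbert module over a Kirchberg algebra form a
simple purely infinite algebra $D$. So for a non-zero $h\in D_+$ and a
positive contraction $u\in D$ there is a contraction $J\in\overline{hD}$ with
$J^*J$ arbitrarily close to $u$. If $u$ is a projection we can have $J^*J=u$.

In the first lemma it is important that $z$ is chosen before $E$.

\begin{lem}\label{int}
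Let $E'$ be a non-zero $A$-module over a unital Kirchberg algebra $C$. Let
$\F\subset A$ be compact and $\eps>0$. There is a positive contraction
$z\in\K(E')$ with the following property. For every $A$-module $E$ over $C$
and every compact set $\mathcal{S}\subset\K(E)$ there is an
$(\F,\eps)$-central contraction $V\in\K(E,E')$ such that $\|zV-V\|\leq\eps$
and $\|V^*VT-T\|\leq\eps$ for $T\in\mathcal{S}$ with $\|T\|\leq1$.
\end{lem}
\begin{pf}
We may assume that $\F$ is a finite self-adjoint set of contractions
containing $1$. Let $\F'$ consist of the products of two elements of $\F$. Fix
a small $\delta>0$ and a pure state $\omega$ of $A$.

By nuclearity the identity of $A$ is approximated on $\F'$ by a composition of
unital completely positive maps $\psi\colon A\to M_d$ and
$\phi\colon M_d\to A$. The representation $\pi_\omega$ is faithful and its
range contains no non-zero compact operator. So $\psi$ is approximated by maps
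$a\mapsto(\omega(b_i^*ab_j))_{i,j}$ with $b_i\in A$ (1.7.1 of \cite{BO}).
Writing $\phi(e_{ij})=\sum_lc_{li}^*c_{lj}$ we obtain
$$
\Big\|a-\sum_{l,i,j=1}^d\omega(b_i^*ab_j)c_{li}^*c_{lj}\Big\|<\delta,
\qquad a\in\F'.
$$
All later approximations are taken with a tolerance $\delta'$ which is small
compared with $\delta$ and these data.

By excision \cite{AAP} there is a positive $f\in A$ of norm one with
$f(b_i^*ab_j-\omega(b_i^*ab_j))f$ small for $a\in\F'$. Replacing $f$ by
$\min(2f,1)$ we may assume that $fg=g$ for some non-zero $g\in A_+$. As $\pi$
is faithful, $\pi(g)\K(E')\pi(g)\neq0$. Functional calculus in its closure
gives non-zero positive contractions $h,z_0\in\K(E')$ with $\pi(f)h=h=z_0h$.
Choose a positive contraction $z\in\K(E')$ such that each
$(z-1)\pi(b_i)z_0$ is small.

Given $E$ and $\mathcal{S}$, take $u$ from a quasi-central approximate unit of
$\K(E)$ so that $uT\approx T$ for $T\in\mathcal{S}$ and $[c_{li},u]\approx0$.
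Working in $\K(E^d\oplus E')$ we find contractions
$J_1,\ldots,J_d\in\K(E,E')$ with ranges in $\overline{hE'}$ and
$J_l^*J_m\approx\delta_{lm}u$. Put
$$
V=\sum_{l,i}\pi(b_i)J_l\pi(c_{li}).
$$
Since $z_0J_l=J_l$, we have $\|zV-V\|<\delta$. Since $\pi(f)J_l=J_l$,
$$
V^*\pi(a)V\approx\sum_{l,i,j}\omega(b_i^*ab_j)\pi(c_{li})^*u\pi(c_{lj}),
$$
and so $\|V^*\pi(a)V-u\pi(a)\|<2\delta$ for $a\in\F'$. In particular
$\|V^*V-u\|<2\delta$. Expanding $[a,V]^*[a,V]$ gives $\|[a,V]\|^2\leq8\delta$
for $a\in\F$. For small $\delta$ the operator $(1+2\delta)^{-1/2}V$ is as
required.
\end{pf}

We next attach a covariant system $E_\xi$ to each $\xi\in S^{k-1}$. Choose a
non-zero covariant Hilbert space representation of $(A,\alpha)$. If
$\xi\in\Sigma(\alpha)$, choose it as in Lemma~\ref{ground}(2). The image of
$A\rtimes_\alpha G$ is separable and nuclear, so it embeds in $\mathcal{O}_2$
\cite{KP}, and hence non-unitally in $\Oi$. Let $\Hil_\xi$ be the closed right
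ideal of $\Oi$ which it generates.

The crossed product acts non-degenerately on the Hilbert $\Oi$-module
$\Hil_\xi$, by compact operators. Thus $\Hil_\xi$ carries a covariant pair
$(\pi,W)$, and we write $W_t=e^{it\cdot H}$. As $A$ is unital, $f(H)$ is
compact for $f\in C_0(\R^k)$. If $\xi\in\Sigma(\alpha)$, the spectrum of $H$
lies in $\{p\cdot\xi\geq0\}$. We put
$$
E_\xi=\Hil_\xi\otimes B_1,\qquad U_t=W_t\otimes\beta'_t.
$$
The operators $f(H)$, for bounded continuous $f$, act on the first factor and
are invariant. The isometries $r_m$ act on the second factor. They are
invariant and commute with $\pi(A)$ and all $f(H)$.

The second lemma makes an operator almost invariant, at the cost of shifting
the energy of its target. It is a form of Fell's absorption principle.

\begin{lem}\label{ave}
For $\eps\in(0,1)$ there are a lattice $\Gamma\subset\R^k$ and a closed ball
$\Omega\subset G$ about $0$ with the following property. Let $E$ be a
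covariant system and $V\in\K(E,E_\xi)$ a contraction with compact spectrum.
Let $\Lambda$ be a finite subset of $\Gamma$ containing all points of $\Gamma$
within distance $1$ of $-\Sp(V)$. Then there is a compact contraction
$X\colon E\to\bigoplus_{\lambda\in\Lambda}E_\xi[\lambda]$ such that:
\begin{enumerate}
\item $X$ is $\eps$-invariant;
\item $\|[a,X]\|\leq\eps\|a\|+\max_{y\in\Omega}\|[\alpha_y(a),V]\|$ for
$a\in A$;
\item $X^*X$ is within $\eps$ of the closed convex hull of
$\{y\cdot(V^*V):\ y\in\Omega\}$;
\item $f(H)V=V$ implies $f(H)X=X$, and $VS=V$ implies $XS=X$ for invariant
$S\in\calL(E)$.
\end{enumerate}
\end{lem}
\begin{pf}
Put $\delta=\eps/(1+\sqrt k)$ and $\Gamma=\delta\Z^k$. Take a unit vector
$g\in L^2(G)$ whose Fourier transform is supported in the ball of radius
$\delta$. Choose $\Omega$ with $\int_{G\setminus\Omega}|g|^2\leq\eps^2/4$. Let
$G$ act on $L^2(G)\otimes E_\xi$ by translation tensored with $U$, and let $A$
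act on the second factor. The formula
$$
(X_0x)(y)=g(y)\,(y\cdot V)x
$$
defines a compact contraction $X_0\colon E\to L^2(G)\otimes E_\xi$. The
operator $t\cdot X_0$ is given by the same formula with $g(y-t)$ in place of
$g(y)$. So $\|t\cdot X_0-X_0\|\leq\delta|t|$. By covariance
$$
\|[a,X_0]\|^2\leq\int|g(y)|^2\|[\alpha_{-y}(a),V]\|^2dy,\qquad
X_0^*X_0=\int|g(y)|^2\,y\cdot(V^*V)\,dy.
$$
Thus $X_0$ satisfies (2) and (4), and (3) with $\eps/2$.

Decompose $L^2(G)=\bigoplus_{\lambda\in\Gamma}L_\lambda$, where $L_\lambda$ is
the spectral subspace of the translation group for the cube
$\lambda+[0,\delta)^k$. The function $g(y)e^{iy\cdot p}$ has spectral support
within $\delta$ of $-p$. Likewise the range of $X_0$ has spectral support, in
the first factor, within $\delta$ of $-\Sp(V)$. So it lies in
$\bigoplus_{\lambda\in\Lambda}L_\lambda\otimes E_\xi$. On each $L_\lambda$ we
replace translation by $t$ with the scalar $e^{it\cdot\lambda}$. This changes
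the action by at most $\delta\sqrt k|t|$, so $X_0$ is $\eps$-invariant for the
new action.

Let $(\eta_{\lambda m})_m$ be an orthonormal basis of $L_\lambda$. For
$\lambda\in\Lambda$ and $m\leq m_0$ let $R$ send $\eta_{\lambda m}\otimes x$
to $r_mx\in E_\xi[\lambda]$, and let $R$ vanish on the remaining summands.
Then $R$ is a partial isometry which intertwines the new action, $\pi(A)$ and
all $f(H)$. As $X_0$ is compact, $R^*RX_0\to X_0$ when $m_0\to\infty$. Take
$X=RX_0$ with $m_0$ large.
\end{pf}

\begin{pfof}{Theorem~\ref{abs}}
It suffices to obtain the estimates with $O(\eps)$, where the implied
constants are absolute. We may assume that $\eps<1$ and that $\F$ consists of
contractions satisfying $\|\alpha_t(a)-a\|\leq L|t|$. Take $\Gamma,\Omega$
from Lemma~\ref{ave} and put $\F_1=\{\alpha_y(a):\ y\in\Omega,\ a\in\F\}$. If
$f(p)=\int\check f(t)e^{it\cdot p}dt$ is smooth with compact support, then on
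every $\Hil_\xi$
\begin{equation}\label{comm}
\|[a,f(H/N)]\|\leq\frac LN\int|t||\check f(t)|\,dt,\qquad a\in\F_1.
\end{equation}
Hence these commutators tend to zero as $N\to\infty$ for every
$f\in C_0(\R^k)$. For $j=1,2,3$ fix a smooth $\chi_j\colon\R^k\to[0,1]$ which
is $1$ for $|p|\leq j$ and $0$ for $|p|\geq j+1$. Choose $\eta\in(0,1)$ with
$\eta L\int|t||\check\chi_1(t)|dt\leq\eps$.

\medskip
{\em Step 1: finitely many directions.}
If $\xi\in\Sigma(\alpha)$, put
$M^0_\xi=\{p:\ |p|\leq4,\ p\cdot\xi\geq0\}$. If $\xi\notin\Sigma(\alpha)$,
then $\xi\notin\Sigma(\beta')$ by hypothesis. We then take $M$ from
Lemma~\ref{lower} for $\beta'$ and $\xi$, and put
$M^0_\xi=M+\{p:\ |p|\leq4\}$. In both cases let $M_\xi$ be the closed
$\eta/2$-neighbourhood of $M^0_\xi+\eta\xi$. This is a compact set on which
$\mu\cdot\xi\geq\eta/2$. By compactness of the sphere there is a finite set
$\Xi\subset S^{k-1}$ such that for every $\lambda\in\R^k$ some $\zeta\in\Xi$
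satisfies
\begin{equation}\label{inward}
\mu\cdot\lambda\leq-\eta|\lambda|/4\qquad\mbox{for all }\mu\in M_\zeta.
\end{equation}

\medskip
{\em Step 2: the energy scale.}
For $\xi\in\Xi$ let $z_\xi\in\K(\Hil_\xi)$ be given by Lemma~\ref{int} for
$(\F_1,\eps)$, with $C=\Oi$. Fix $\xi_0\in\Xi$. The same lemma with $C=B$
gives an $(\F_1,\eps)$-central contraction $V_0\in\K(E_0,E_{\xi_0})$ such that
$\|(V_0^*V_0-1)(y\cdot T)\|\leq\eps$ for $y\in\Omega$. Starting with $\eps/2$
and smoothing, we may assume that $\Sp(V_0)$ is compact.

For $N\in\N$ define on $\Hil_\xi$, and so on $E_\xi$, the compact invariant
operators
$$
e_\xi=\chi_3(H/N),\quad e'_\xi=\chi_2(H/N),\quad
d_\xi=(e_\xi-e'_\xi)^{1/2},\quad c_\xi=\chi_1\big(8H/(\eta N)\big).
$$
The function defining $c_\xi$ is supported in $|p|\leq\eta N/4$, and
$c_\xi\to1$ strictly as $N\to\infty$. Fix $N\geq4/\eta$ so large that, for all
$\xi\in\Xi$, the operators $e_\xi,e'_\xi,d_\xi$ are $(\F_1,\eps)$-central and
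$$
\|c_\xi z_\xi-z_\xi\|\leq\eps,\qquad\|c_{\xi_0}V_0-V_0\|\leq\eps.
$$

Let $\hat E_\xi$ be $E_\xi$ with $W_t$ replaced by $e^{it\cdot\Phi_\xi(H)}$,
where
$$
\Phi_\xi(p)=p+\eta N\big(1-\chi_1(p/N)\big)\xi.
$$
By (\ref{comm}) and the choice of $\eta$, the system $\hat E_\xi$ satisfies
condition (1) of the theorem. Its action agrees with that of $E_\xi$ where
$|H|\leq N$, and with that of $E_\xi[\eta N\xi]$ where $|H|\geq2N$.

Apply Lemma~\ref{ave} to $c_{\xi_0}V_0$. By part (4) of that lemma the range
of the resulting operator lies where $|H|\leq N$, so the change of action does
not affect it. We obtain a finite set $\Lambda_0\subset\Gamma$ and a compact
contraction
$$
X\colon E_0\to\bigoplus_{\lambda\in\Lambda_0}\hat E_{\xi_0}[\lambda].
$$
It is $(\F,O(\eps))$-central and $\eps$-invariant, and it satisfies
$e'_{\xi_0}X=X$ and $\|X^*XT-T\|=O(\eps)$.

\medskip
{\em Step 3: moving one boundary.}
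Let $\xi,\zeta\in\Xi$. By the choice of $z_\zeta$ there is an
$(\F_1,\eps)$-central contraction $V_1\in\K(\Hil_\xi,\Hil_\zeta)$ with
$\|z_\zeta V_1-V_1\|\leq\eps$ and $\|V_1^*V_1d_\xi-d_\xi\|\leq\eps$. Then
$\|c_\zeta V_1-V_1\|\leq3\eps$. If $\xi\in\Sigma(\alpha)$, put $s=1\in B_1$.
Otherwise take $s\in B_1$ from Lemma~\ref{lower} for $\xi$, $N$ and $\eps$.
Consider
$$
V=c_\zeta V_1d_\xi\otimes s\in\K(E_\xi[\eta N\xi],E_\zeta).
$$
It is an $(\F_1,O(\eps))$-central contraction with
$\|V^*V-d_\xi^2\|=O(\eps)$.

Every point of $-\Sp(V)$ has the form $p+\eta N\xi-p'-p''$. Here $p$ lies in
the spectrum of $H$ on $\Hil_\xi$ and $|p|\leq4N$, while $|p'|\leq\eta N/4$
and $p''\in\Sp(s)$. In both cases $p-p''\in NM_\xi^0$. Since $1\leq\eta N/4$,
all points within distance $1$ of $-\Sp(V)$ lie in $NM_\xi$.

We may therefore apply Lemma~\ref{ave} with
$\Lambda_\xi=\Gamma\cap NM_\xi$. By part (4) the resulting operator
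$Y_{\zeta\xi}$ satisfies $f(H)Y_{\zeta\xi}=Y_{\zeta\xi}$ if $f=1$ on
$|p|\leq N$, and $Y_{\zeta\xi}f(H)=Y_{\zeta\xi}$ if $f=1$ on $|p|\geq2N$. So
$t\cdot Y_{\zeta\xi}$ is unchanged when we pass to the modified actions on
both sides. Thus for every $\lambda$ we have a compact contraction
$$
Y_{\zeta\xi}\colon\hat E_\xi[\lambda]\to
\bigoplus_{\mu\in\Lambda_\xi}\hat E_\zeta[\lambda+\mu].
$$
It is $(\F,O(\eps))$-central and $\eps$-invariant, and
$e'_\zeta Y_{\zeta\xi}=Y_{\zeta\xi}$. As $d_\xi$ is invariant, we also have
$\|Y_{\zeta\xi}^*Y_{\zeta\xi}-d_\xi^2\|=O(\eps)$.

\medskip
{\em Step 4: closing up.}
For $R>0$ consider the finite set
$$
\V=\{(\lambda,\xi)\in\Gamma\times\Xi:\ |\lambda+\mu|\leq R
\mbox{ for all }\mu\in NM_\xi\}.
$$
We claim that, if $R$ is large, then for each $(\lambda,\xi)\in\V$ there is a
$\zeta\in\Xi$ such that $(\lambda+\mu,\zeta)\in\V$ for all
$\mu\in\Lambda_\xi$. Let $\rho$ be the radius of a ball about $0$ containing
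all $NM_\zeta$, $\zeta\in\Xi$. If $|\lambda|\leq R-2\rho$ any $\zeta$ will do.
Otherwise choose $\zeta$ by (\ref{inward}). For $\mu\in NM_\xi$ and
$\mu'\in NM_\zeta$ we get
\begin{equation}\label{ball}
|\lambda+\mu+\mu'|^2\leq|\lambda+\mu|^2+2\lambda\cdot\mu'+3\rho^2
\leq R^2-\frac{\eta N}{2}(R-2\rho)+3\rho^2.
\end{equation}
This is at most $R^2$ for large $R$, which proves the claim. We also take $R$
so large that $\Lambda_0\times\{\xi_0\}\subset\V$.

Put
$$
E=\bigoplus_{(\lambda,\xi)\in\V}\hat E_\xi[\lambda],\qquad
e=\bigoplus_\V e_\xi,\qquad e'=\bigoplus_\V e'_\xi,
$$
and regard $X$ as a map into $E$. Number the summands $1,\ldots,n$, and let
$p_m$ be the projection onto the $m$th one. By the claim, Step~3 gives an
operator $Y_m$ from the $m$th summand into $E$. Define
$$
Y=\sum_{m=1}^nr_mY_mp_m.
$$
For any operators $S_m\colon p_mE\to E$, the operator $S=\sum r_mS_mp_m$
satisfies $S^*S=\bigoplus S_m^*S_m$, and so $\|S\|=\max\|S_m\|$. We apply this
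to $Y$, $[a,Y]$ and $t\cdot Y-Y$. It shows that the estimates of Step~3 hold
for $Y$, with constants independent of $n$. Conditions (1)--(3) follow, and
the isometries $r_m$ give (4).

\medskip
{\em Step 5: condition $(5)$.}
By shifting and taking direct sums it suffices to treat a single $\hat E_\xi$.
Write $\chi_2(\cdot/N)$ as a finite sum of continuous functions $f_l\geq0$,
such that $|\Phi_\xi-\nu_l|\leq\eps$ on the support of $f_l$ for some
$\nu_l\in\R^k$. Discard those with $f_l(H)=0$, and put
$E'=\bigoplus_lqB[\nu_l]$.

By pure infiniteness of $\K(\Hil_\xi\oplus q\Oi)$ there are isometries
$w_l\in\K(q\Oi,\Hil_\xi)$ with range in $\overline{f_l(H)\Hil_\xi}$. There are
also contractions $v_l\in\K(\Hil_\xi,q\Oi)$ with $(v_l^*v_l-1)f_l(H)^{1/2}$
arbitrarily small. Let $Z_1$ be the row with entries $w_l\otimes r_l$, and
$Z_2$ the column with entries $v_lf_l(H)^{1/2}\otimes1$. Then $Z_1$ is an
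isometry with $eZ_1=Z_1$, and it is $\eps$-invariant by the norm formula in
Step~4. Moreover $Z_2^*Z_2\leq e'$, the difference is as small as we wish, and
$$
(t\cdot Z_2-Z_2)^*(t\cdot Z_2-Z_2)\leq\eps^2|t|^2\sum_lf_l(H)\leq\eps^2|t|^2.
$$
This proves (5).
\end{pfof}

\section{Approximation by cocycle perturbations}

For sequences $\bE=(E_n)$ and $\bE'=(E'_n)$ of Hilbert $B$-modules put
$$
\K_\infty(\bE,\bE')=\prod_n\K(E_n,E'_n)\Big/\bigoplus_n\K(E_n,E'_n).
$$
A single module is regarded as a constant sequence. For $A$-modules we call an
element $x=(x_n)$ {\em central} if $\|[a,x_n]\|\to0$ for all $a\in A$. For
$G$-modules we call it {\em invariant} if
$\sup_{|t|\leq1}\|t\cdot x_n-x_n\|\to0$. Let $\calC_A(\bE)$ and $\calC_G(\bE)$
be the \cstar s of central and of invariant elements of $\K_\infty(\bE,\bE)$.
For systems let $\calC(\bE)$ be their intersection. The algebra of a direct
summand is regarded as a corner. We make $B$ a $G$-module by $\beta$, and an
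$A$-module by the inclusion $\iota\colon A\to B$; its identity operator is
$1_B$.

We shall find a projection in an algebra $\calC$ which is equivalent to $1_B$
in $\calC_A$, and to the identity of a sequence of $G$-modules in $\calC_G$.
Composing the two equivalences will give the cocycles. We use three known
results.
\begin{enumerate}
\item[(K1)] For $G=\R^k$ and separable $G$-algebras $C,D$, the forgetful map
$KK^G(C,D)\to KK(C,D)$ is bijective (Section~5 of \cite{Kas}).
\item[(K2)] A Kasparov module which represents zero in $KK^G(C,D)$, or in
$KK(C,D)$, becomes operator homotopic to a degenerate module after a
degenerate module is added (5.11 of \cite{BS}; see also \cite{Th}).
\item[(K3)] If a \cstar\ contains a full properly infinite projection, then
every element of its $K_0$-group is the class of such a projection. Two such
projections with the same class are Murray--von Neumann equivalent
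(\cite{Cu}; see 4.1.4 of \cite{Ror}).
\end{enumerate}

\begin{lem}\label{index}
There are a covariant system $E_0$ and an element $\kappa\in K_0(\calC(E_0))$
with the following properties.
\begin{enumerate}
\item There is an invariant isometry $j\in\K(B,E_0)$ such that the image of
$\kappa$ in $K_0(\calC_G(E_0))$ is $[jj^*]$.
\item There is an $A$-module $E_A$ such that the image of $\kappa$ in
$K_0(\calC_A(E_0\oplus B\oplus E_A))$ is $[1_B]$.
\item There is a central isometry $j'\in\K_\infty(B,E_0)$.
\end{enumerate}
\end{lem}
\begin{pf}
Compressing by $\pi(1)$, we may take all Kasparov modules and operator
homotopies to have unital representations. Let $(E,F)$ be an equivariant
Kasparov $(A,B)$-module, with $E=E^+\oplus E^-$. Define $\M(E)$ like
$\calC(E)$ but with adjointable operators, so that $\calC(E)$ is an ideal of
$\M(E)$.

By Lemma~1.4 of \cite{Kas}, $\K(E)$ has an approximate unit $(u_n)$ of even
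elements which is central and invariant as a sequence. Put
$F_n=(1-u_n)F(1-u_n)$. The operators $[a,F]$ are compact, and
$\{t\cdot F-F:\ |t|\leq1\}$ is a norm-compact set of compact operators. Hence
$(F_n)\in\M(E)$. Each $F_n-F$ is compact, so $(F_n)$ defines an odd
self-adjoint unitary in $\M(E)/\calC(E)$ which does not depend on $(u_n)$. It
is an equivalence, in this quotient, between the projections onto $E^+$ and
$E^-$. By excision it has an index in $K_0(\calC(E))$.

The index is additive and invariant under operator homotopy. It vanishes for a
degenerate module, because then $F$ itself is a unitary lift. In the same way
equivariant $(\C,B)$-modules have an index in $K_0(\calC_G)$, and
non-equivariant $(A,B)$-modules have one in $K_0(\calC_A)$. These indices are
compatible with the inclusions of $\calC$. In both cases the evenly graded
module $(B,0)$ has index $[1_B]$.

By (K1) we can choose $(E,F)$ with class $[\iota]$ in $KK(A,B)$. Let $\kappa$
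be its index. The sum of $(E,F)$ and the oddly graded module $(B,0)$ is zero
in $KK(A,B)$. So by (K2), $\kappa=[1_B]$ in
$K_0(\calC_A(E\oplus B\oplus E_A))$ for some $A$-module $E_A$. The same sum is
zero in $KK(\C,B)$, and hence in $KK^G(\C,B)$ by (K1). So $\kappa=[1_B]$ in
$K_0(\calC_G(E\oplus B\oplus E_G))$ for some $G$-module $E_G$.

Let $\Hil$ be the GNS space of an $\alpha$-invariant state. With $A$ acting on
the first factor, $\Hil\otimes(B\oplus E_G)$ is a covariant system. The cyclic
vector identifies $B\oplus E_G$ with an invariant direct summand of it. Also
$L^2(G)\otimes B$ is a covariant system under
$$
(\pi(a)x)(y)=\beta_y(\alpha_{-y}(a))x(y),\qquad(U_tx)(y)=\beta_t(x(y-t)).
$$
If $g_n\in L^2(G)$ are unit vectors with supports shrinking to $0$, then the
maps $b\mapsto g_n\otimes b$ define a central isometry $j'$. Hence
$$
E_0=E\oplus\big(\Hil\otimes(B\oplus E_G)\big)\oplus\big(L^2(G)\otimes B\big)
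$$
has the three properties.
\end{pf}

\begin{pfof}{Theorem~\ref{main}}
By Proposition~\ref{nec} only (2)$\Rightarrow$(1) remains. Take
$E_0,E_A,\kappa,j,j'$ from Lemma~\ref{index}. By continuity of $K_0$, the
class $\kappa$ comes from some $\kappa_0\in K_0(D_0)$ with
$D_0\subset\calC(E_0)$ separable. Moreover $\kappa_0$ becomes $[jj^*]$ in some
separable $D_1\subset\calC_G(E_0)$ containing $D_0$ and $jj^*$. Let $T$ be a
strictly positive contraction in the C$^*$-subalgebra of
$\K_\infty(E_0,E_0)$ generated by $D_1$ and $j'j'^*$, and lift it to a
sequence of contractions $T_n$.

Let $(\F_n)$ be an increasing sequence of finite sets with dense union in $A$.
Apply Theorem~\ref{abs} to $\F_n$, $1/n$, $E_0$ and $T_n$. We obtain sequences
$\bE,\bE'$ and elements $e,e',X,Y,Z_1,Z_2$ for which the approximate relations
of that theorem hold exactly. All six elements are invariant, and the first
four are central. We write $r_m$ for the sequences of isometries given by
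Theorem~\ref{abs}(4). As $X^*XT=T$, the element $X^*X=X^*eX$ acts as a unit on
$D_1$ and on $j'j'^*$. Put $\tilde\bE=\bE\oplus E_0$, and let $I$ be the
closed ideal of $\calC(\tilde\bE)$ generated by $e$. Then $D_0\subset I$.

\medskip
{\em Construction of the projection.}
Put $x_m=r_{2m}e'^{1/2}+r_{2m+1}Y$ for $m\geq1$. By Theorem~\ref{abs}(3) and
(4),
$$
x_l^*x_m=\delta_{lm}e,\qquad ex_m=x_m.
$$
Thus $x_m\in I$, and $v=x_1+(1-e)^{1/2}$ is an isometry in the unitization of
$I$. The projection $P_0=1-vv^*$ lies in $I$. For $m\geq2$ we have
$v^*x_m=0$, so $P_0x_m=x_m$. Hence every finite direct sum of copies of $e$ is
Cuntz subequivalent to $P_0$, and in particular $P_0$ is full in $I$. As $P_0$
is a projection in the ideal generated by $e$, the projection $P_0\oplus P_0$
is subequivalent to such a direct sum. So $P_0$ is properly infinite. By (K3)
there is a full properly infinite projection $P\in I$ whose class is the image
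of $\kappa_0$ in $K_0(I)$.

\medskip
{\em The central equivalence.}
We work in $\calC_A(\tilde\bE\oplus B\oplus E_A)$. Given an element $S$ of
this algebra, apply Lemma~\ref{int} term by term with target module $B$. This
gives a central $V$ with $1_BV=V$ and $V^*VS=S$. So $1_B$ is full. The same
lemma with source $B\oplus B$ shows that $1_B$ is properly infinite. The
projection $P$ is full as well, since the ideal it generates contains $e$, and
$$
1_B=(Xj')^*e(Xj').
$$
By Lemma~\ref{index}(2) and (K3) there is a central
$w_1\in\K_\infty(B,\tilde\bE)$ with
$$
w_1^*w_1=1_B,\qquad w_1w_1^*=P.
$$

\medskip
{\em The invariant equivalence.}
Let $I_G$ be the closed ideal of $\calC_G(\tilde\bE\oplus\bE')$ generated by
$e$. It contains $I$ and $D_1$. So $P$ is full in $I_G$, and $[P]=[jj^*]$ in
$K_0(I_G)$. Let $Q$ be the projection onto $\bE'$. Then
$Q=Z_1^*eZ_1\in I_G$. The ideal generated by $Q$ contains $e'=Z_2^*QZ_2$,
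hence $Y=e'Y$, and hence $e=e'+Y^*Y$. Thus $Q$ is full in $I_G$.

From $q\oplus q\sim q$ in $\Oi$ we get $Q\oplus Q\sim Q$. So $Q$ is properly
infinite and $[Q]=0$ in $K_0(I_G)$. The fixed isometries in $B$ show that
$jj^*$ is properly infinite. Now (K3) gives $P\sim jj^*+Q$ in $I_G$. Composing
with $j^*\oplus1$ we obtain an invariant
$w_2\in\K_\infty(\tilde\bE,B\oplus\bE')$ with
$$
w_2^*w_2=P,\qquad w_2w_2^*=1.
$$

\medskip
{\em The cocycles.}
The element $w=w_2w_1$ is unitary. By polar decomposition it is represented,
for large $n$, by unitaries $w^{(n)}\in\K(B,B\oplus E'_n)$. Define
$$
u^n_t=w^{(n)*}\,(t\cdot w^{(n)})\in\K(B)=B.
$$
Since $B\oplus E'_n$ is a $G$-module, $u^n$ is a norm-continuous
$\beta$-cocycle, and
$$
\Ad u^n_t\beta_t(a)=w^{(n)*}\big(t\cdot(w^{(n)}aw^{(n)*})\big)w^{(n)}.
$$
As $w_1$ is central, $waw^*=w_2\pi(a)w_2^*$ for $a\in A$. Now $w_2$ is
invariant, $E_0$ is covariant, and $\bE$ satisfies Theorem~\ref{abs}(1). Using
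also the compactness of $\{\alpha_t(a):\ |t|\leq1\}$, we deduce that
$$
\sup_{|t|\leq1}\big\|t\cdot(w^{(n)}aw^{(n)*})
-w^{(n)}\alpha_t(a)w^{(n)*}\big\|\to0.
$$
Hence $\Ad u^n_t\beta_t(a)\to\alpha_t(a)$ uniformly for $|t|\leq1$. By the
group law the convergence is uniform on bounded sets.
\end{pfof}

\begin{pfof}{Theorem~\ref{AI}}
(1)$\Rightarrow$(2) is clear, and (2)$\Rightarrow$(3) is the theorem of Powers
and Sakai. Assume (3), so that $\Sigma(\alpha)=S^{k-1}$. Every Kirchberg
algebra absorbs $\Oi$ \cite{KP}, so its trivial action is $\Oi$-absorbing.
Apply Theorem~\ref{main} with $A=B$ and $\beta$ trivial. The cocycles are then
norm-continuous unitary representations of $\R^k$. Each has the form
$\exp(i\sum_jt_jh_j)$ with commuting self-adjoint $h_j\in B$, which gives (1).
\end{pfof}

\begin{pfof}{Corollary~\ref{class}}
By Theorem~\ref{main} with $A=B$, two $\Oi$-absorbing actions are
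approximately equivalent exactly when they have the same $\Sigma$. This set is
closed by Lemma~\ref{ground}. Given a closed set, take $\gamma$ from
Proposition~\ref{range}. Then $\id_B\otimes\gamma\otimes\id_{\Oi}$ is an
$\Oi$-absorbing action on $B\otimes\Oi\otimes\Oi\cong B$ which realizes it.
\end{pfof}

\small
\begin{thebibliography}{99}

\bibitem{AAP} C.A. Akemann, J. Anderson, G.K. Pedersen, Excising states of
C$^*$-algebras, Canad. J. Math. 38 (1986), 1239--1260.

\bibitem{BS} S. Baaj, G. Skandalis, C$^*$-alg\`ebres de Hopf et th\'eorie de
Kasparov \'equivariante, K-Theory 2 (1989), 683--721.

\bibitem{BiS} R. Bieri, R. Strebel, Valuations and finitely presented
metabelian groups, Proc. London Math. Soc. 41 (1980), 439--464.

\bibitem{BC} B. Blackadar, J. Cuntz, The structure of stable algebraically
simple C$^*$-algebras, Amer. J. Math. 104 (1982), 813--822.

\bibitem{BR} O. Bratteli, D.W. Robinson, {\em Operator algebras and quantum
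statistical mechanics}, Vol.~2, second edition, Springer, 1997.

\bibitem{Br} L.G. Brown, Extensions of AF algebras: the projection lifting
problem, Proc. Sympos. Pure Math. 38, Part 1 (1982), 175--176.

\bibitem{BO} N.P. Brown, N. Ozawa, {\em C$^*$-algebras and finite-dimensional
approximations}, Amer. Math. Soc., 2008.

\bibitem{CT} J. Christensen, K. Thomsen, KMS states on the crossed product
C$^*$-algebra of a homeomorphism, arXiv:1912.06069.

\bibitem{Cu} J. Cuntz, K-theory for certain C$^*$-algebras, Ann. of Math. 113
(1981), 181--197.

\bibitem{ET} G.A. Elliott, K. Thomsen, The bundle of KMS state spaces for
flows on a unital C$^*$-algebra, arXiv:2109.06464.

\bibitem{GS} J. Gabe, G. Szab\'o, The dynamical Kirchberg--Phillips theorem,
Acta Math. 232 (2024), 1--77.

\bibitem{Kas} G.G. Kasparov, Equivariant $KK$-theory and the Novikov
conjecture, Invent. Math. 91 (1988), 147--201.

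\bibitem{KP} E. Kirchberg, N.C. Phillips, Embedding of exact C$^*$-algebras in
the Cuntz algebra $\mathcal{O}_2$, J. Reine Angew. Math. 525 (2000), 17--53.

\bibitem{K00} A. Kishimoto, Locally representable one-parameter automorphism
groups of AF algebras and KMS states, Rep. Math. Phys. 45 (2000), 333--356.

\bibitem{K03} A. Kishimoto, Non-commutative shifts and crossed products,
J. Funct. Anal. 200 (2003), 281--300.

\bibitem{K12} A. Kishimoto, Quasi-diagonal flows II, Math. Scand. 111 (2012),
261--295.

\bibitem{K14} A. Kishimoto, Approximately inner flows, arXiv:1410.8213.

\bibitem{KR} A. Kishimoto, D.W. Robinson, Quasi-diagonal flows,
arXiv:0812.4588.

\bibitem{MS12} H. Matui, Y. Sato, Strict comparison and
$\mathcal{Z}$-absorption of nuclear C$^*$-algebras, Acta Math. 209 (2012),
179--196.

\bibitem{MS14} H. Matui, Y. Sato, Decomposition rank of UHF-absorbing
C$^*$-algebras, Duke Math. J. 163 (2014), 2687--2708.

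\bibitem{PR} C. Pasnicu, M. R\o rdam, Purely infinite C$^*$-algebras of real
rank zero, J. Reine Angew. Math. 613 (2007), 51--73.

\bibitem{Pim} M.V. Pimsner, A class of C$^*$-algebras generalizing both
Cuntz--Krieger algebras and crossed products by $\Z$, Fields Inst. Commun. 12
(1997), 189--212.

\bibitem{PS} R.T. Powers, S. Sakai, Existence of ground states and KMS states
for approximately inner dynamics, Comm. Math. Phys. 39 (1975), 273--288.

\bibitem{Ror} M. R\o rdam, {\em Classification of nuclear, simple
C$^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{Sch} J. Schweizer, Dilations of C$^*$-correspondences and the
simplicity of Cuntz--Pimsner algebras, J. Funct. Anal. 180 (2001), 404--425.

\bibitem{Sz} G. Szab\'o, The classification of Rokhlin flows on
C$^*$-algebras, Comm. Math. Phys. 382 (2021), 2015--2070.

\bibitem{Th} K. Thomsen, Duality in equivariant $KK$-theory, Pacific J. Math.
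222 (2005), 365--397.

\end{thebibliography}
\end{document}
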